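# Classification of decreasing self-similar profiles and the blow-up threshold for the Keller–Segel system in three dimensions and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the radially decreasing backward self-similar solutions of the parabolic-elliptic Keller–Segel system in every dimension $d\ge3$. For $3\le d\le 9$ they form a single sequence $(U_n)_{n\ge0}$, with exactly one profile for each number of intersections with the singular steady state. Each $U_n$ is nondegenerate and has exactly $n$ radial instabilities besides time translation. For $d\ge10$ only the explicit profile $U_0$ exists. We then identify the threshold between spreading and blow-up. For $3\le d\le9$ and a class of data containing all radial log-concave densities, solutions spread below a critical amplitude, blow up with profile $U_1$ at that amplitude, and blow up with profile $U_0$ above it. The maximal density of nearly critical global solutions follows a power law whose exponent depends only on $d$. For $d\ge10$ the threshold blow-up is of type II.

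## 1. Introduction

### 1.1. The parabolic-elliptic Keller–Segel system

We study nonnegative radial solutions of
$$\partial_tu=\Delta u-\nabla\cdot(u\nabla\Phi_u),\qquad -\Delta\Phi_u=u\qquad\text{in }\mathbb R^d,\tag{1.1}$$
a model of chemotaxis and of overdamped gravitational collapse. A bounded radial datum generates a classical solution on a maximal interval $[0,T)$. When $T<\infty$, the blow-up is of type I if $(T-t)\|u(t)\|_{L^\infty}$ is bounded, and of type II otherwise.

With $r=|x|$, the reduced mass is
$$w(t,r)=r^{-d}\int_0^ru(t,r')\,r'^{d-1}dr',\qquad\text{so that}\qquad u=dw+rw_r .$$
Setting $s=-\log(T-t)$ and $W(s,r)=(T-t)\,w(t,r\sqrt{T-t})$ turns (1.1) into
$$\partial_sW=W_{rr}+\Big(\frac{d+1}r-\frac r2+rW\Big)W_r-W+dW^2.\tag{1.2}$$
A *profile* is a function $U=dW+rW'$, where $W\in C^2([0,\infty))$ is a positive steady state of (1.2) with $W'(0)=0$. We say that $u$ *blows up with profile* $U$ if $(T-t)u(t,\sqrt{T-t}\,\cdot)\to U$ uniformly as $t\to T$.

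### 1.2. The two-dimensional case

In the plane, the conserved mass decides the fate of a localized solution, and the threshold is $8\pi$. We refer to Buseghin and Collot [4] for the classification of the radial dynamics and its history. No conserved quantity plays this role when $d\ge3$.

### 1.3. The higher dimensional case

For $d\geq 3$, radial type I singularities at the origin converge to a profile [11]. Besides $U\equiv1$, there is the explicit profile of Brenner, Constantin, Kadanoff, Schenkel and Venkataramani [3]:
$$W_0=\frac4{2(d-2)+r^2},\qquad U_0=\frac{4(d-2)(2d+r^2)}{(2(d-2)+r^2)^2}.$$
For $3\le d\le9$, infinitely many profiles have been obtained by shooting [3, 14] and by matched asymptotics [24]. Other radial singularities include flat type I solutions [23], collapsing rings [7] and, for $d\ge11$, concentrating steady states [15, 21]. For decreasing data of finite mass and $3\le d\le9$, however, every singularity is described by a nonconstant decreasing profile [5, 11, 22, 26].

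The set of these profiles was not known. Its classification is recorded as open in [12, 18], and [18] also points out that the relation between the shooting and the matched families is not understood.

Glogić and Schörkhuber [12] proved the radial stability of $U_0$ for $d=3$, and Li and Zhou [19] removed the symmetry assumption. Collot and Zhang [9] showed that each profile $U_n$ of the shooting family is stable with codimension $N_n-1$, where $N_n$ is the number of nonpositive eigenvalues of the linearized operator. The equality $N_1=2$ rested on the numerical work of [3], and the absence of a zero eigenvalue was conjectured in [9, Remark 3.4]. Li, Sun and Zhang [18] recently determined the unstable spectrum of the matched profiles for $d=3$ and $n$ sufficiently large, including the nonradial modes. Their analysis, like that of [8] for the heat equation, is perturbative as $n\to\infty$.

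### 1.4. Main results

The linearized operator at a steady state $W$ of (1.2) is
$$L[W]f=-f''-\Big(\frac{d+1}r-\frac r2+rW\Big)f'+(1-2dW-rW')f .$$
For the profiles below, it is self-adjoint with compact resolvent in $L^2(\rho\,dr)$, where $\rho=r^{d+1}\exp(-r^2/4+\int_0^rr'W\,dr')$; see [9]. Time translation produces the eigenvalue $-1$.

**Theorem 1.1 (Classification and spectrum of the profiles).** *Let $d\ge3$. For a profile $U$, the following conditions are equivalent:*

(a) *$U$ is nonincreasing and nonconstant;*

(b) *$\limsup_{r\to\infty}r^2W(r)\le4$.*

*Call such a profile admissible.*

(i) *Dimensions $3\le d\le9$: the admissible profiles form a sequence $(U_n)_{n\ge0}$ with $U_0(0)<U_1(0)<\cdots\to\infty$. The function $W_n$ meets the singular steady state $2/r^2$ exactly $n+1$ times, transversally.*

(ii) *Dimensions $d\ge10$: $U_0$ is the only admissible profile.*

(iii) *Spectrum: in all cases, $L_n=L[W_n]$ has exactly $n$ eigenvalues below $-1$, the simple eigenvalue $-1$, and no eigenvalue in $(-1,0]$. Thus $N_n=n+1$.*

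The shooting profiles satisfy (b), see [9, Lemma 2.1], where $\Phi_n=W_n/2$. So do the matched profiles, which are close to $2/r^2$ at infinity. Both families therefore belong to the sequence in (i). Part (iii) proves the conjecture of [9] and shows that the stable manifold constructed there has codimension exactly $n$.

For the second result, fix
$$u_0\in L^1\cap L^\infty(\mathbb R^d),\quad u_0\not\equiv0,\quad u_0\text{ nonnegative, radial and nonincreasing},\tag{1.3}$$
and let $u_A$ be the solution with datum $Au_0$, for $A>0$. We call $u_0$ *one-humped* if $r^{2-d}\int_{|x|<r}u_0\,dx$ is first nondecreasing and then nonincreasing in $r$. This holds whenever $r^2u_0(r)$ has that shape. In particular it holds for log-concave data, such as Gaussians and indicator functions of balls.

**Theorem 1.2 (Universality of the threshold).** *Let $d\ge3$ and assume (1.3). There is $A_*\in(0,\infty)$ such that $u_A$ is global and tends uniformly to $0$ for $A<A_*$, and blows up in finite time for $A\ge A_*$.*

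(i) *Critical profile: if $3\le d\le9$, then $u_{A_*}$ blows up with profile $U_n$ for some $n\ge1$. If $u_0$ is one-humped, then $n=1$, and $u_A$ blows up with profile $U_0$ for every $A>A_*$.*

(ii) *Critical exponent: if $3\le d\le9$ and $u_0$ is one-humped, then*
$$\sup_{t\ge0}\|u_A(t)\|_{L^\infty}=(A_*-A)^{-1/\lambda_d+o(1)}\qquad\text{as }A\uparrow A_*,\tag{1.4}$$
*where $-\lambda_d$ is the unique eigenvalue of $L_1$ below $-1$.*

(iii) *High dimensions: if $d\ge10$, then the blow-up of $u_{A_*}$ is of type II, and every $u_A$ with a type I blow-up has profile $U_0$.*

**Remark 1.3.**

- A universal threshold solution together with a universal power law is known as critical collapse, after the numerical discoveries of Choptuik [6] in general relativity. Formula (1.4) is the counterpart of the subcritical scaling in [10]. For threshold solutions of the supercritical heat equation, see Matano and Merle [20].
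- To our knowledge, (iii) gives the first decreasing type II solutions in dimension $10$, the case left between [22] and [21].
- We do not classify nonmonotone profiles. By Theorem 1.1, they must violate (b).

### 1.5. Novelties

The profiles $U_n$, $n\geq1$, are not explicit, and no small parameter is available for fixed $n$. The proof rests on two observations.

First, $1/W$ is an affine function of $r^2$ for each of the three explicit steady states $1/d$, $W_0$ and $2/r^2$. For a general profile, the slope of $1/W$ solves an equation with a sign structure. This confines the oscillations around $2/r^2$ to $r^2<2(d-2)$, bounds their size, and rules them out when $d\ge10$. A lower bound on the same slope is used for the evolution problem in [26].

Second, we bound the Prüfer angle of the linearized equation by that of an explicit vector field, through an arbitrary number of oscillations. Combining test functions with a variable coefficient, and deducing uniqueness from nondegeneracy, are ideas familiar from Kwong's work on ground states [17]. Here they are applied to an oscillating solution.

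Theorem 1.2 then follows from comparison and intersection arguments, of the kind used in [3, 13, 20].

**Organization of the paper.** Section 2 introduces the variables. Section 3 contains the a priori bounds. In Section 4 we count the eigenvalues and prove Theorem 1.1. In Section 5 we prove Theorem 1.2. The Appendix lists some explicit constants; no differential equation is solved numerically.

## 2. Notations

### 2.1. The partial mass framework

Throughout, $m=d-2$, $h=r^2w$ and $M=r^mh$. For a radial solution of (1.1),
$$w_t=w_{rr}+\frac{d+1}rw_r+rww_r+dw^2,\qquad M_t=M_{rr}+\frac{h-m-1}rM_r,\tag{2.1}$$
$$(h-2)_t=\Delta(h-2)+u\,(h-2)\quad\text{in }\mathbb R^d.\tag{2.2}$$
The equation for $w$ obeys the comparison principle. We use the following known facts.

**Proposition 2.1.** *The properties (1.3) and the mass are preserved by (1.1). Assume (1.3) and $T<\infty$. If $3\le d\le9$, the blow-up is of type I. For any $d\ge3$, if the blow-up is of type I, then $(T-t)u(t,\sqrt{T-t}\,\cdot)$ converges locally uniformly to a nonconstant profile.*

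The type I estimate is due to [22] and the convergence to [11]. For the statement in this form, including the exclusion of constants, see [5, Theorems 2.1 and 2.2].

### 2.2. The profile equation

In the rest of this section and in Sections 3 and 4, $W$ is the local steady state of (1.2) with $W(0)=a/d>0$ and $W'(0)=0$, and $h=r^2W$. Thus $a=U(0)$, and $U_0$ corresponds to $a_0=2d/m$. A dot denotes $d/d\tau$, where $\tau=\log r$. Set
$$X=\frac{r^2}2,\quad\mu=m-X,\quad k=h-2,\quad z=\dot h,\quad p=z+mk,\quad q=2m+p=r^2U .$$
Then $\dot X=2X$, and the profile equation takes the equivalent forms
$$\ddot k+\mu\dot k+qk=0,\qquad\dot z+(\mu+k)z+mkh=0,\qquad\dot q=Xz-qk.\tag{2.3}$$
The constants $h=0$ and $h=2$ solve (2.3). Hence, while $h>0$, the zeros of $k$ and of $z$ are simple, with $k>0$ at local maxima and $k<0$ at local minima.

The linearization of (2.3) is
$$\mathcal L\psi=\ddot\psi+(\mu+k)\dot\psi+(q+mk)\psi .$$
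With $\psi=r^2f$, the equation $L[W]f=-\lambda f$ becomes $\mathcal L\psi=2\lambda X\psi$. From (2.3),
$$\mathcal Lz=2Xz,\qquad\mathcal Lk=pk,\qquad\mathcal L(kh/2)=z\,(z+kh/2).\tag{2.4}$$

### 2.3. The slope variable

Where $h>0$, put
$$y=\frac{2z}h,\quad Y=\frac{y(4-y)}2,\quad g=4-h-y,\quad v=\frac gh,\quad P=\dot v,\quad Z=-P-vy .$$
Then
$$1+v=\frac d{dX}\Big(\frac2W\Big),\qquad v(-\infty)=\frac{m-2d/a}{d+2},\tag{2.5}$$
and $v\equiv0$ exactly for $U_0$. Equation (2.3) gives $\dot y=-(\mu+k)y-2mk-y^2/2$, and therefore
$$hP=2mk+y(\mu-g),\qquad\dot y=-Y-hP,\qquad\tfrac12h^2Z=\dot z+kz=-\mu z-mkh.\tag{2.6}$$
Differentiating once more, with $\varrho>0$ a solution of $\dot\varrho=(\mu+y-g)\varrho$, we obtain
$$\frac d{d\tau}(\varrho P)=\varrho\,z\,v(1+v),\qquad\dot Z=\mu P.\tag{2.7}$$
Both $\varrho$ and $P$ tend to $0$ as $\tau\to-\infty$.

## 3. A priori bounds for the profiles

### 3.1. Nodal structure

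**Lemma 3.1.** *Let $U$ be a profile for which $h$ is bounded.*

(i) *As $\tau\to\infty$, we have $h\to\ell\notin\{0,2\}$ and $Xz\to m\ell(\ell-2)$, while $P$, $Z$ and $\varrho$ tend to $0$. If $\ell=4$, then $U=U_0$.*

(ii) *Every nonzero solution of $\mathcal L\psi=2\lambda X\psi$ satisfies either $\dot\psi/\psi\to-2\lambda$ or $\dot\psi/\psi\sim X$. Eigenfunctions fall in the first case, and $\dot z/z\to-2$.*

(iii) *If $k(\tau')=0$, and $z\ne0$ and $v>0$ on $[\tau',\infty)$, then $X(\tau')<m$ and $zZ<0$ on $[\tau',\infty)$.*

*Proof.* (i) Since $h$ is bounded, variation of constants in (2.3) gives
$$z(\tau)=\int_\tau^\infty\exp\Big(-\int_\tau^{\sigma}(X-m-k)\Big)\,m\,(kh)(\sigma)\,d\sigma .$$
Hence $|z|\le CX^{-1}\sup_{[\tau,\infty)}|kh|$ for large $\tau$. So $h$ converges, and the other limits follow from this formula and (2.6).

If $\ell\in\{0,2\}$, integration yields $\sup_{[\tau,\infty)}|h-\ell|\le CX^{-1}\sup_{[\tau,\infty)}|h-\ell|$. Then $h$ is constant, which is impossible. If $\ell=4$, then $v\to0$, and (2.7) gives $|P|\le CX^{-2}\sup_{[\tau,\infty)}|v|$. The same argument shows that $v\equiv0$.

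(ii) The quotient $S=\dot\psi/\psi$ solves
$$\dot S=X(S+2\lambda)-S^2+O(1+|S|).$$
Fix $\varepsilon>0$. If $S+2\lambda\ge\varepsilon$ at a sufficiently late time, this inequality persists and $S/X\to1$. If $S+2\lambda\le-\varepsilon$ at such a time, then $S$ reaches $-\infty$ at a zero of $\psi$ and returns from $+\infty$, which leads to the previous case. When $S\sim X$, we have $|\psi|=e^{(1+o(1))r^2/4}$, so $r^{-2}\psi\notin L^2(\rho\,dr)$. The last assertion follows from (2.4) and (i).

(iii) Integrating the first identity in (2.7) from infinity gives $zP<0$ on $[\tau',\infty)$. The second then gives $zZ<0$ on the part of this half-line where $X\ge m$. Since $Z(\tau')=-\mu z/2$, we must have $X(\tau')<m$. Thus $zZ<0$ at $\tau'$, and $|Z|$ increases from there until $X=m$. ∎

For $a>a_0$, by (2.5), the orbit $(h,z)$ starts in
$$\mathcal D=\{h>0,\ v>0\}=\{h>0,\ z<h(4-h)/2\}.$$
While it stays there, $h<4$ and $z<2$, and the solution can be continued because (2.3) is linear in $z$. By (2.7), $P>0$ up to and including the first zero of $z$, so the orbit cannot leave $\mathcal D$ before that zero.

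Any exit from $\mathcal D$ is transversal and has $z\ne0$. Indeed, an exit through $h=0$ has $z<0$ by uniqueness. An exit through $v=0$ has $P<0$, because $v=P=0$ would force $v\equiv0$ by (2.7). It also has $z>0$, since $P>0$ at $(h,z)=(4,0)$ by (2.6).

We define
$$\mathcal A=\{a>a_0:\text{ the orbit stays in }\mathcal D\text{ for all }\tau\}.$$

**Lemma 3.2.** *Let $a\in\mathcal A$. Then $U>0$, and $U'<0$ for $r>0$. The function $z$ has a finite number $n\ge1$ of zeros $\sigma_i$, the function $k$ has $n+1$ zeros $\tau_i$, and*
$$\tau_0<\sigma_1<\tau_1<\dots<\sigma_n<\tau_n,\qquad X(\tau_n)<m.\tag{3.1}$$
*If $n$ is even, then $\dot z+kz<0$ on $[\tau_n,\infty)$.*

We call $n$ the *index* of $a$, and we give $a_0$ the index $0$.

*Proof.* By Lemma 3.1, $z$ has the sign of $\ell-2$ for large $\tau$. If $z$ never vanished, $\varrho P$ would be positive and increasing, contrary to $\varrho P\to0$. The interlacing follows from the sign of $k$ at its extrema. The bound on $X(\tau_n)$ and the last assertion follow from Lemma 3.1(iii) and (2.6).

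At a zero of $q$ we have $\dot q=-mXh<0$. After such a zero, $z<-mh$ forever, so that $\ell=0$. This is excluded, hence $U>0$.

Finally, $\dot U=z/2-Uh$. At a zero of $\dot U$ we have $U=y/4<1$ and $\ddot U=q(1-U)>0$. Since $U>0$ tends to $0$, it follows that $\dot U<0$ everywhere. ∎

**Lemma 3.3.** *For a profile, each of the conditions (a) and (b) is equivalent to $a\in\mathcal A\cup\{a_0\}$.*

*Proof.* If $a\in\mathcal A\cup\{a_0\}$, both conditions hold. If $a=1$, both fail. Consider a profile with $a\notin\mathcal A\cup\{1,a_0\}$. Let $\tau_*$ be its exit time from $\mathcal D$ if $a>a_0$, and let $\tau_*=-\infty$ otherwise.

**Step 1.** *Condition (a) fails.* Suppose $a>1$. Just after $\tau_*$ we have $-1<v<0$, $z>0$ and $P<0$. As long as $v\ge-1$, the last two inequalities persist. Indeed, $\varrho P$ is nonincreasing by (2.7), while $hP=2mk>0$ at a maximum of $k$.

Assume that $v>-1$ forever. Then $0<y<4$ and $h$ is increasing. If $h$ is bounded, then $\mu-g\to-\infty$. If $h\to\infty$, the same holds, because $P<0$ and (2.6) give $\mu-g<-mk/2$. In both cases $\varrho\to0$. Since $\varrho P$ is negative and nonincreasing, $P\to-\infty$, a contradiction.

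So $v$ reaches $-1$, with $P<0$, at some radius $r_1$. There $W'=0$ and $W''>0$, hence $W(r_1)<1/d$. If $a<1$, the same is true with $r_1=0$. Thus $W$ is not nonincreasing, and neither is $U$.

**Step 2.** *We have $v<0$ whenever $\tau>\tau_*$ and $X<d+2$.* This is clear up to $r_1$. After $r_1$, we have $W'>0$, that is $v<-1$, as long as $\omega=1/d-W$ is positive. On that interval,
$$\omega''+\Big(\frac{d+1}r-\frac r2\Big)\omega'+\omega=(1-dW)\omega+rWW'\ge0 .$$
The function $\chi=2(d+2)-r^2$ solves the corresponding homogeneous equation, and $\omega'\chi-\omega\chi'\ge0$ at $r_1$. So $\omega/\chi$ is nondecreasing, and $\omega$ cannot vanish while $\chi>0$.

**Step 3.** *Condition (b) fails.* Otherwise Lemma 3.1 applies with $\ell<4$, so $v(\infty)>0$.

If $\ell<2$, the last interval of monotonicity of $k$ starts at a positive maximum, and $v>0$ on the part of it where $k\le0$.

If $\ell>2$, consider the maximal half-line on which $z>0$ and $v>0$. There $P<0$ by (2.7), so $v>v(\infty)$. As $v$ is negative somewhere, this half-line starts at a zero of $z$, which is a negative minimum of $k$.

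In both cases Lemma 3.1(iii) applies at the last zero $\tau'$ of $k$. Then $\tau'>\tau_*$, $X(\tau')<m$ and $v(\tau')>0$, contrary to Step 2. ∎

### 3.2. The first maximum

For $a\in\mathcal A$, write $k_1=k(\sigma_1)\in(0,2)$ and $X_1=X(\sigma_1)$. The *angle* of a nonvanishing vector function $b$ is a continuous function $\theta$ with $b=|b|(\sin\theta,\cos\theta)$.

**Lemma 3.4.** *If $a\in\mathcal A$, then $X_1<2+mk_1/2$ or $X_1\le m-6$.*

*Proof.* Suppose that both inequalities fail, and let $q_1=2m+mk_1$. Let $f$ solve
$$\ddot f+\mu\dot f+q_1f=0,\qquad f(\sigma_1)=1,\quad\dot f(\sigma_1)=0 .$$
Then $F=-\ddot f-2\dot f$ solves $\ddot F+\mu\dot F+(q_1-4X)F=0$, with $F(\sigma_1)=q_1>0$. The quotient $S=\dot F/F$ satisfies
$$\dot S=X(S+4)-S^2-mS-q_1,\qquad S(\sigma_1)=S_1:=X_1+2-m>-4 .$$
At $S=S_1$ the right-hand side equals
$$(X-X_1)(S_1+4)+2X_1-4-mk_1,$$
which is positive after $\sigma_1$. Hence $S\ge S_1$, and then $S\to\infty$. Since $\frac d{d\tau}(X\dot f)=-XF$, we get $\dot f<0$ after $\sigma_1$, and l'Hôpital's rule gives $\dot f/f\to+\infty$. The angle of $(f,\dot f)$ therefore starts at $\pi/2$, stays below $3\pi/2$, and tends to $\pi$.

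As long as $z\le0$ we have $q\le q_1$. By Sturm comparison, the angle of $(k,z)$, started from $\pi/2$, is at most that of $(f,\dot f)$. But it equals $3\pi/2$ at $\sigma_2$ if $n\ge2$, and tends to $3\pi/2$ if $n=1$. This is a contradiction. ∎

**Proposition 3.5.** *If $m\ge8$, then $\mathcal A$ is empty. If $4\le m\le7$ and $a\in\mathcal A$, then*
$$k_1<\frac{8-m}{m\gamma_m},\qquad\gamma_m=\min\big(5+\sqrt{m+2},\ 6+\sqrt{m-2}\big).$$

*Proof.* Let $m\ge4$ and $a\in\mathcal A$. On $(-\infty,\sigma_1]$ we have $0\le y<4$, $g>0$ and $\xi:=P/v>0$. By (2.6) and (2.7),
$$\dot\xi=Y-(\mu+y-g+\xi)\xi,\qquad\dot y=-Y-g\xi,\qquad2mk=g\xi+y(g+X-m).\tag{3.2}$$
In particular $2mk_1=(2-k_1)\xi(\sigma_1)$, so that $\xi(\sigma_1)>mk_1$.

**Step 1.** *An auxiliary function.* Let $\nu=\min(m-4,4)$ and $m'=\max(m-8,0)$. Define
$$J=\dot\xi+\nu\xi+\tfrac12\xi^2=Y-B\xi-\tfrac12\xi^2,\qquad B=2y+h+m'-X .$$
Near $\tau=-\infty$ we have $J>0$, because $\xi$ is a smooth function of $X$ which vanishes at $X=0$ with positive slope. On the other hand,
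$$J(\sigma_1)=\xi\,(X_1-2-m'-k_1-\xi/2)<0$$
by Lemma 3.4. Let $\tau_*$ be the last zero of $J$ before $\sigma_1$. Then $\dot J(\tau_*)\le0$ and $Y(\tau_*)>0$. Moreover $\xi$ decreases on $[\tau_*,\sigma_1]$, so $mk_1<\xi(\tau_*)$.

**Step 2.** *The derivative of $J$ at $\tau_*$.* We have
$$\dot J=(2-y)\dot y-\xi\,(2\dot y+hy/2-2X)-(B+\xi)\dot\xi .$$
At $\tau_*$, we may substitute $\dot\xi=-\xi(\nu+\xi/2)$ and $X=2y+h+m'+\xi/2-Y/\xi$. Using also $h-g=2k+y$ and $Y-hy/2=yg/2$, we find
$$\frac{\dot J}\xi=(\nu-4+y)\frac Y\xi+2m'+R+\frac32Y+\Big(2g+1+\frac\nu2\Big)\xi+\frac{\xi^2}4,\tag{3.3}$$
where $R=4k+6y+\frac32yg$.

We claim that $R\ge\frac72Y$, and that $R\ge\frac92Y$ if $g\le1$.

- If $k\le0$, then $4k\ge-2y$ by (3.2), and $g\ge2-y$. Hence $R\ge7y-\frac32y^2\ge\frac72Y$.
- If $k\ge0$, then $y\le2$, and $R=(4-\frac32y)k+9y-\frac32y^2\ge\frac72Y$.
- If $g\le1$, then $R=8+2y+g(\frac32y-4)\ge\min(8+2y,\,4+\frac72y)$. Both numbers exceed $9y-\frac94y^2=\frac92Y$.

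**Step 3.** *Conclusion.* If $m\ge8$, then $\nu=4$ and (3.3) is positive, contrary to $\dot J(\tau_*)\le0$.

If $m\le7$, then $\nu=m-4$. Since $y\ge Y/2$, the arithmetic-geometric mean inequality gives
$$y\frac Y\xi+\Big(2g+\frac{m-2}2\Big)\xi\ge\sqrt{4g+m-2}\;Y .$$
Distinguishing $g\ge1$ from $g\le1$, we deduce from (3.3) that $(8-m)Y/\xi\ge\gamma_mY$ at $\tau_*$. Thus $mk_1<\xi(\tau_*)\le(8-m)/\gamma_m$. ∎

### 3.3. Size of the oscillations

For $1\le m\le7$, let $\mu_0,K,\kappa,\bar z,\bar p$ be the constants of the Appendix.

**Lemma 3.6.** *Let $m\le7$ and let $a\in\mathcal A$ have index $n$. Then:*

- *$\mu\ge\mu_0$ on $(-\infty,\sigma_n]$;*
- *$-\kappa<k\le K$ on $[\tau_0,\tau_n]$;*
- *$z(\tau_i)<\bar z$ for every even $i\ge2$;*
- *if $m\ge4$, then $p\le\bar p$ on $(-\infty,\tau_n]$.*

*Proof.* Let $G(k)=k^2+k^3/3$ and $E=z^2/2+mG(k)$. Then
$$\dot E=-(\mu+k)z^2,$$
and $\mu>0$ up to $\tau_n$ by (3.1). Write $k_i=k(\sigma_i)$. For odd $i$, the energy decreases on $[\tau_{i-1},\sigma_i]$, starting from a value less than $2$. Hence
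$$mk_i^2<2,\qquad z\ge\sqrt{2m(k_i^2-k^2)}\quad\text{on }[\tau_{i-1},\sigma_i].\tag{3.4}$$

**Step 1.** *The damping.* On $[\sigma_n,\tau_n]$ we have $q\le\hat q:=2m+\max(2,\sqrt{2m})$. This follows from $z<2$ if $n$ is even, and from (3.4) if $n$ is odd. On this interval $\zeta=-z/k$ runs from $0$ to $+\infty$, with
$$\dot\zeta=\zeta^2-\mu\zeta+q\le\zeta^2+\hat q .$$
So $\tau_n-\sigma_n\ge\pi/(2\sqrt{\hat q})$ and $X(\sigma_n)\le me^{-\pi/\sqrt{\hat q}}$. By (A.1), $\mu\ge\mu_0$ up to $\sigma_n$.

**Step 2.** *The maxima for $m\le3$.* For odd $i$, (3.4) gives
$$2>mG(k_i)+\int_0^{k_i}(\mu+k)z\,dk\ge mG(k_i)+\sqrt{2m}\Big(\frac\pi4\mu_0k_i^2+\frac{k_i^3}3\Big).$$
By (A.2), $k_i<K$.

**Step 3.** *From a maximum to the next minimum.* Let $i\le n$ be even and assume $k_{i-1}\le K$. Suppose that $k$ reaches $-\kappa$ on $[\sigma_{i-1},\sigma_i]$. Until then $E$ is nonincreasing, since $\kappa\le\mu_0$. Thus $z^2\ge2m(G(-\kappa)-G(k))$.

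The function
$$\frac{G(-\kappa)-G(k)}{k+\kappa}=\kappa-k-\frac{k^2-k\kappa+\kappa^2}3$$
is concave in $k$. It equals $\kappa(2-\kappa)$ at $-\kappa$, and is nonnegative at $3\kappa/4$ because $\kappa\le12/13$. Consequently $k_{i-1}\ge3\kappa/4$, and
$$z^2\ge\frac{8m}7(2-\kappa)(k+\kappa)\Big(\frac{3\kappa}4-k\Big)\qquad\text{for }-\kappa\le k\le\frac{3\kappa}4 .$$
Integrate $(\mu_0+k)|z|$ over this range. Since $\sqrt{8/7}\cdot\frac\pi2\cdot(\frac78)^2>1.28$, we obtain
$$G(K)\ge G(-\kappa)+1.28\sqrt{\frac{2-\kappa}m}\Big(\mu_0-\frac\kappa8\Big)\kappa^2 .$$
This contradicts (A.3). Hence $k_i>-\kappa$.

**Step 4.** *From a minimum to the next maximum.* On $[\sigma_i,\tau_i]$ we have $dE/dk\le|k|z$. The maximum $z_{\max}$ of $z$ on this interval therefore satisfies
$$z_{\max}^2\le2mG(-\kappa)+\kappa^2z_{\max}.$$
By (A.4), $z_{\max}<\bar z$. The next maximum of $k$, if there is one, is at most $\bar z/\sqrt{2m}$.

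Steps 2–4 finish the proof for $m\le3$. For $m\ge4$, Proposition 3.5 and (A.5) give $k_1\le K$ and $\bar z/\sqrt{2m}\le K$, so Steps 3 and 4 apply inductively.

**Step 5.** *The bound on $p$.* By (2.3), $p$ increases where $k<0<z$ and decreases where $z<0<k$. It is negative where $k,z<0$. Its maximum on $(-\infty,\tau_n]$ is thus attained either at $\tau_n$ with $n$ even, where $p<\bar z\le\bar p$, or on an interval $[\tau_{i-1},\sigma_i]$ with $i$ odd. On the latter, $d(\log q)/dk\ge-k/z$. With (3.4), this gives
$$q\le m(2+K)e^{K/\sqrt{2m}}\le2m+\bar p,$$
by (A.5). ∎

## 4. Eigenvalues and uniqueness of the profiles

### 4.1. Nondegeneracy

The function $\psi=\partial_ah$ solves $\mathcal L\psi=0$. It is the solution regular at the origin: $\psi\sim r^2/d$ and $\dot\psi/\psi\to2$ as $\tau\to-\infty$.

**Proposition 4.1.** *Let $a\in\mathcal A\cup\{a_0\}$ have index $n$. Then $\psi$ has exactly $n+1$ zeros, $\dot\psi/\psi\sim X$ as $\tau\to\infty$, and the conclusion of Theorem 1.1(iii) holds.*

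*Proof.* We use the Sturm oscillation theorem [27]. The eigenvalues of $L[W]$ are simple, the $j$-th eigenfunction has $j-1$ zeros, and the number of negative eigenvalues equals the number of zeros of $\psi$. Since $z$ has $n$ zeros, $-1$ is the $(n+1)$-th eigenvalue. Hence $\psi$ has at least $n+1$ zeros. By Lemma 3.1(ii), it remains to show that it has no more, and that $\dot\psi/\psi\not\to0$.

**Step 1.** *The explicit profile.* At $a=a_0$, the function $\tilde v=\partial_av$ satisfies
$$\frac d{d\tau}\big(\varrho\,\dot{\tilde v}\big)=\varrho z\tilde v,\qquad\tilde v(-\infty)>0,$$
by (2.7) and (2.5). Since $z>0$, both $\tilde v$ and $\varrho\dot{\tilde v}$ are positive and increasing, so $\tilde v$ grows faster than any power of $X$. By (2.5), $\tilde v=-\frac d{dX}(4X\psi/h^2)$. Therefore $\psi$ has exactly one zero and grows faster than any power of $X$, as required.

From now on $a\in\mathcal A$, so $m\le7$ by Proposition 3.5.

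**Step 2.** *Barriers for the angle.* Let $\theta$ and $\theta_z$ be the angles of $(\psi,\dot\psi)$ and $(z,\dot z)$, both starting from $\operatorname{arccot}2$. Then
$$\dot\theta=\mathcal F(\tau,\theta):=\cos^2\theta+(\mu+k)\sin\theta\cos\theta+(q+mk)\sin^2\theta .$$
Given functions $\beta$ and $\Theta$, set
$$b=\beta\,(z,\dot z)-(\Theta,\dot\Theta),\qquad\Omega=z\dot\Theta-\dot z\Theta .$$
Where $b\ne0$, its angle $\vartheta$ satisfies
$$|b|^2\big(\dot\vartheta-\mathcal F(\tau,\vartheta)\big)=\mathcal B:=-\dot\beta\,\Omega-(\beta z-\Theta)(2X\beta z-\mathcal L\Theta).\tag{4.1}$$
If $\Omega>0$, then $b\ne0$, we can choose $\vartheta\in(\theta_z,\theta_z+\pi)$, and decreasing $\beta$ increases $\vartheta$. We shall construct $b$ with $\mathcal B\ge0$.

**Step 3.** *The barrier on $(-\infty,\tau_n]$.* Here $0<X<m$. We take $\Theta=k$ and $\beta=c/X$, with $c>0$ chosen below. By (2.3) and (2.4),
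$$\Omega=z^2+\mu kz+qk^2,\qquad\dot\Omega+(\mu+k)\Omega=kz(p-2X).$$
Near $-\infty$, $\Omega=z^2-k\dot z>0$. At a zero of $\Omega$, the positivity of $q$ forces $kz<0$ and $q\le\mu^2/4<2m$. Then $p<0$ and $\dot\Omega>0$. So $\Omega$ has no first zero, and $\Omega>0$ throughout.

Substitution in (4.1) gives
$$X\mathcal B=c\Big[\Big(2-2c-\frac q8\Big)z^2+\frac q8(z+4k)^2\Big]-Xpk^2-\dot c\,\Omega.\tag{4.2}$$
The bracket is nonnegative whenever $q\le16(1-c)$.

*Case $4\le m\le7$.* Let $\bar q=2m+\bar p$ and
$$c(X)=1-\frac{\bar q}{16}-\frac{\bar p}2\int_0^X\frac{dX'}{\bar q-(m-X')^2/4}.$$
By (A.6), $c\ge c(m)>\bar z/2$. The bracket in (4.2) is nonnegative by Lemma 3.6. If $p\le0$, so are the other terms. If $0<p\le\bar p$, then
$$-\dot c\,\Omega\ge X\bar p\,\frac{q-\mu^2/4}{\bar q-\mu^2/4}\,k^2\ge Xpk^2,$$
because $\mu^2/4<2m$. Hence $\mathcal B\ge0$.

For $m\le3$ we take the constant $c=\bar z/2$. Then $2m\le16(1-c)$, so only the points where $p>0$ need attention.

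*Case $m=1$, $c=2/3$.* Using $z=p-k$ and $X\le1$, we get
$$\frac{X\mathcal B}c\ge\frac23p^2+\frac83k^2+pk\Big(\frac23+p-\frac k2\Big)\ge\frac83p|k|+pk\Big(\frac23+p-\frac k2\Big).$$
This is nonnegative for $0\le k<2$. It is also nonnegative for $k<0$, where $p-k/2<z<2$.

*Case $m\in\{2,3\}$, $c=1/2$.* With $D=m-2+2X$, we have
$$2X\mathcal B=(1+k)p^2-Dpk^2+m(4-m)k^2 .$$
Since $0<p<2+mk$, we have $k>-1$. The expression is thus nonnegative as soon as
$$D^2k^2\le4m(4-m)(1+k)\qquad\text{or}\qquad Dp\le m(4-m).$$
If $m=2$, or if $m=3$ and $\tau\le\tau_0$, then $D\le4$; in the latter case this uses $\mu\ge1.9$. The first inequality then holds for $-1/2\le k\le K$, and the second for $k\le-1/2$. If $m=3$ and $\tau\ge\tau_0$, then $D\le7$ and $-0.36\le k\le0.52$, so the first inequality holds.

In all cases $\mathcal B\ge0$ and $c\ge\bar z/2$. As $\tau\to-\infty$,
$$b\to\big(2+4c(0)W(0),\ 8c(0)W(0)\big),$$
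whose angle exceeds $\operatorname{arccot}2$. By comparison, $\theta<\vartheta$ on $(-\infty,\tau_n]$.

**Step 4.** *The barrier on $[\tau_n,\infty)$.* If $n$ is odd, then $k<0$ and $z<0$ after $\tau_n$. We take $\Theta=k$ and $\beta=0$, which gives $\mathcal B=-pk^2\ge0$. The angle of $b=-(k,z)$ equals $(n+1)\pi$ at $\tau_n$ and tends to $(n+\frac32)\pi$.

If $n$ is even, then $k>0$ and $z>0$ after $\tau_n$. We take
$$\Theta=\frac{kh}2,\qquad\beta=\frac{z+\Theta}{2X}.$$
By (2.4), $\mathcal B=-\dot\beta\,\Omega$. Lemma 3.2 gives
$$\Omega=(1+k)z^2-\Theta\dot z>0,\qquad2X\dot\beta=(\dot z+kz)-z-2\Theta<0 .$$
Hence $\mathcal B>0$. Moreover $b\to(-\Theta(\infty),0)$, while $\theta_z\to n\pi+\operatorname{arccot}(-2)\in((n+\frac12)\pi,(n+1)\pi)$. So again $\vartheta\to(n+\frac32)\pi$.

In both cases $(\Theta,\dot\Theta)$ is continuous at $\tau_n$, and $\beta$ jumps downwards. For even $n$ this uses $z(\tau_n)<\bar z\le2c$. Thus $\vartheta$ jumps upwards, and $\theta<\vartheta$ on all of $\mathbb R$.

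**Step 5.** *Conclusion.* The angle $\theta$ crosses multiples of $\pi$ only upwards, so $\psi$ has at most $n+1$ zeros, hence exactly $n+1$. For large $\tau$, both $\theta$ and $\vartheta$ lie in $((n+1)\pi,(n+2)\pi)$. There $S=\cot\theta$ exceeds $S_b=\cot\vartheta$, which tends to $0$, and
$$\frac d{d\tau}(S-S_b)\ge(X-m-k-S-S_b)(S-S_b).$$
If $S=\dot\psi/\psi$ tended to $0$, the positive function $S-S_b$ would eventually increase while tending to $0$. This is impossible. ∎

### 4.2. Conclusion

*Proof of Theorem 1.1.* Lemma 3.3 gives the equivalence of (a) and (b). Proposition 3.5 then gives (ii), and Proposition 4.1 gives (iii). It remains to describe $\mathcal A$ for $m\le7$.

For $a\in(a_0,\infty)\setminus\mathcal A$, let $\mathcal N(a)$ be the number of zeros of $z$ before the exit from $\mathcal D$. These zeros are simple, and the exit is transversal with $z\ne0$. So $(a_0,\infty)\setminus\mathcal A$ is open and $\mathcal N$ is locally constant on it.

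**Step 1.** *The jump of $\mathcal N$ at a profile.* Let $a_*\in\mathcal A\cup\{a_0\}$ have index $n$, and mark its solution with a star. We claim that every $a>a_0$ close to $a_*$, with $a\ne a_*$, lies outside $\mathcal A$, and that
$$\mathcal N(a)=n\quad\text{if }a<a_*,\qquad\mathcal N(a)=n+1\quad\text{if }a>a_*.\tag{4.3}$$

The difference $\delta=h-h_*$ solves
$$\ddot\delta+(\mu+k)\dot\delta+\big(z_*+m(k+k_*+2)\big)\delta=0 .$$
Choose $\bar\tau$ so large that, on $[\bar\tau,\infty)$:

- $k_*$ and $z_*$ have the sign $(-1)^n$, and $|z_*|$ decreases;
- $\psi$ has the sign $(-1)^{n+1}$, and $\dot\psi/\psi>1$;
- while $|k|\le2$, the inequality $\dot\delta/\delta\ge1$ is preserved and implies $\ddot\delta/\delta>0$.

For $a$ close to $a_*$, the orbit stays in $\mathcal D$ up to $\bar\tau$, and $z$ has $n$ zeros before $\bar\tau$. When $a_*=a_0$, we use here that no exit precedes the first zero of $z$. At $\bar\tau$ we have $\dot\delta/\delta>1$, and $\delta$ has the sign of $(-1)^{n+1}(a-a_*)$. Then $|\delta|$ grows exponentially and $|\dot\delta|$ increases, so the orbit leaves $\mathcal D$.

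If $a<a_*$, then $\dot\delta$ and $z_*$ have the same sign, and $z=z_*+\dot\delta$ has no further zero.

If $a>a_*$, then $z$ is strictly monotone after $\bar\tau$, so it has at most one further zero. No exit can occur before that zero. Indeed, for odd $n$ we have $z<0$ and $h>h_*>0$ until then. For even $n$ we have $2<h<h_*$ and
$$z<z_*\le h_*(4-h_*)/2<h(4-h)/2 .$$
This proves (4.3).

It follows that $\mathcal A\cup\{a_0\}$ is closed and discrete. By (4.3), its elements $a_0<a_1<a_2<\cdots$ have the indices $0,1,2,\dots$, in this order.

**Step 2.** *The sequence is infinite.* Let $Q=e^\Phi$ be the radial steady state of (1.1) with $-\Delta\Phi=e^\Phi$ and $Q(0)=1$. Its function $h_Q$ solves (2.3) with $X=0$, and (2.6)–(2.7) hold with $X=0$. For $3\le d\le9$, $r^2Q$ oscillates infinitely often around $2m$ [16]. Since $\dot q=-qk$, the functions $h_Q-2$ and $\dot h_Q$ change sign infinitely often.

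As $Q$ is decreasing, $v\ge-1$ along this orbit, and $v(-\infty)=m/(d+2)>0$. If the orbit left $\mathcal D$, then $\dot h_Q$ would stay positive, by the first paragraph of Step 1 in Lemma 3.3. So it remains in $\mathcal D$.

As $a\to\infty$, $a^{-1}W(r/\sqrt a)$ converges in $C^2_{\rm loc}([0,\infty))$ to the reduced mass of $Q$. The number of zeros of $z$ before any exit from $\mathcal D$ therefore tends to infinity. By Step 1, $\mathcal A$ is infinite. ∎

## 5. Dynamical control of the flow at the threshold

In this section $h=r^2w$ refers again to a solution of (1.1) with data as in (1.3). For such solutions $\|u(t)\|_{L^\infty}=d\|w(t)\|_{L^\infty}$. We write $h_n=r^2W_n$ and $\ell_n=\lim_{r\to\infty}h_n$, so that $\ell_0=4$ and $\ell_1<2$.

The limit in Proposition 2.1 is nonincreasing, so it is one of the $U_n$. The convergence is then uniform, because the densities are monotone and $U_n$ vanishes at infinity.

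### 5.1. Global solutions

For a radial function $f$ on $\mathbb R^d$, let $\langle f\rangle_\sigma=(e^{\sigma\Delta}f)(0)$. Put $\ell_*=\langle h_0\rangle_1<4$. The next lemma is the blow-up criterion of Biler and Zienkiewicz [2]. We include its short proof.

**Lemma 5.1.** *A global solution satisfies $\langle h(t)\rangle_\sigma\le\ell_*$ for all $t\ge0$ and $\sigma>0$. In particular, $h\le C_0(d)$.*

*Proof.* Fix $t_1>0$. For $t<t_1$, let $\sigma=t_1-t$ and
$$I(t)=\langle u(t)\rangle_\sigma=\frac{\langle h(t)\rangle_\sigma}{2\sigma}.$$
Integration by parts and the Cauchy–Schwarz inequality give
$$I'=\frac{\langle uh\rangle_\sigma}{2\sigma}=\frac1{2\sigma^2}\Big\langle\frac{h^2}{h_0(\cdot/\sqrt\sigma)}\Big\rangle_\sigma\ge\frac{2I^2}{\ell_*}.$$
Since $I$ is finite before $t_1$, we get $I\le\ell_*/(2\sigma)$. The pointwise bound follows because $r^mh$ is nondecreasing in $r$. ∎

Part (i) of the next lemma is known; see [1].

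**Lemma 5.2.**

(i) *If $\sup_rh(t_0,r)<2$ for some $t_0$, the solution is global and bounded.*

(ii) *If $d\le9$ and $h(t_0,\cdot)\le2$, the solution is global and $\|u(t)\|_{L^\infty}\le C(d)\|u(t_0)\|_{L^\infty}$ for $t\ge t_0$.*

(iii) *For a global solution, $\sup_rh(t,r)\to0$ and $\|u(t)\|_{L^\infty}\to0$.*

*Proof.* (i) The function $2/(\varepsilon+r^2)$ is a supersolution of the equation for $w$. It lies above $w(t_0)$ when $\varepsilon$ is small.

(ii) By (2.2), $h\le2$ persists. Rescale $Q$ so that the first radius $r_1$ with $h_Q(r_1)=2$ satisfies $2/r_1^2=\|w(t_0)\|_{L^\infty}$. Comparison on $\{r<r_1\}$ bounds $w$ by the reduced mass of this steady state, which is at most $C(d)/r_1^2$.

(iii) Fix $\varepsilon\in(0,1)$. We claim that there is $T_1=T_1(d,\varepsilon)$ with the following property. If a global solution has $h\le\varepsilon$ for $r\ge1$ and $t\ge0$, then $h\le\varepsilon$ for $r\ge1/2$ and $t\ge T_1$.

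By Lemma 5.1, there is a smooth function $b(r)\ge h$, depending only on $d$, with $b=1$ for $r\ge2$. Since $M_r\ge0$, $M$ is a subsolution of
$$f_t=f_{rr}+\frac{b-m-1}rf_r .$$
For $\delta\in(0,1)$, let $\Sigma$ be the steady solution with $\Sigma(\delta)=0$ and $\Sigma'=r^m$ for $r\ge2$. Comparison on $(\delta,R)$ gives
$$M(t,1)\le C_0\delta^m+R^m\frac{\Sigma(1)}{\Sigma(R)}+o(1)\qquad\text{as }t\to\infty,$$
where the last term depends only on $d,\delta,R,t$. Note that $\Sigma(R)$ grows like $R^{m+1}$. Choosing $\delta$, then $R$, then $T_1$, we obtain $M(t,1)\le2^{-m}\varepsilon$ for $t\ge T_1$. This proves the claim.

As the mass is finite, $h\le\varepsilon$ for all $t$ and all $r\ge R_0$, for some $R_0$. Apply the claim successively at the scales $2^{-j}R_0$. We find that $h\le\varepsilon$ everywhere for $t\ge\frac43T_1R_0^2$.

Finally, $w$ is bounded by (i), hence uniformly Lipschitz in $r$ for $t\ge1$ by parabolic regularity. Since $r^2w\to0$ uniformly, $w\to0$ uniformly. ∎

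### 5.2. Solutions below $W_1$

Let $3\le d\le9$ and $\lambda=\lambda_d>1$. Let $\phi>0$ satisfy $L_1\phi=-\lambda\phi$. By Lemma 3.1(ii), $\phi$ and $r\phi'$ are bounded and vanish at infinity.

The function $V=2dW_1+rW_1'-1$ is negative for large $r$. Given $\eta\in(0,1/2)$, we can therefore choose $\delta\in(0,\phi(0))$ with $\delta V\le\eta\phi$. Then
$$\begin{aligned}-L_1(\phi+\delta)&\le(\lambda+\eta)(\phi+\delta)-\delta/2,\\-L_1(\phi-\delta)&\ge(\lambda-\eta)(\phi-\delta)+\delta/2.\end{aligned}\tag{5.1}$$

**Lemma 5.3.** *Let $\hat W$ solve (1.2) for $s\ge0$, with $0\le\hat W\le W_1$ and $\hat W(0,\cdot)\not\equiv W_1$. Then $\hat W(s)\to0$ uniformly as $s\to\infty$.*

*Proof.* By (5.1), for small $\varepsilon>0$ the function $W_1-\varepsilon(\phi-\delta)_+$ is a positive stationary weak supersolution of (1.2). By the strong maximum principle, it lies above $\hat W(1,\cdot)$ if $\varepsilon$ is small enough.

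The solution starting from this supersolution decreases to a steady state $W_\infty$, with $0\le W_\infty\le W_1$ and $W_\infty(0)<W_1(0)$. The convergence is uniform because $W_1$ vanishes at infinity.

If $W_\infty\not\equiv0$, it is positive and satisfies (b). By Theorem 1.1 and its value at the origin, it equals $W_0$. This is impossible, since $\ell_0>\ell_1$. ∎

**Proposition 5.4.** *Suppose that $u_{A_0}$ blows up at time $T$ with profile $U_1$. Then, for $A<A_0$ close to $A_0$, the solution $u_A$ exists beyond $T$, and*
$$\sup_{0\le t\le T}\|u_A(t)\|_{L^\infty}=(A_0-A)^{-1/\lambda+o(1)}\qquad\text{as }A\uparrow A_0 .$$

*Proof.* Let $\varepsilon=A_0-A$. Write $W^0$ and $W^A$ for the two reduced masses in the similarity variables attached to $T$. By comparison, $D=W^0-W^A\ge0$. Since the nonlinearity is quadratic,
$$\partial_sD=-L\big[(W^0+W^A)/2\big]D .$$
Fix $\eta$ and $\delta$ as in (5.1).

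**Step 1.** *The linear regime.* For nonnegative nonincreasing densities, $\|W-W_1\|_{L^\infty}\to0$ implies $\|U-U_1\|_{L^\infty}\to0$. Indeed, these monotone functions converge weakly to the continuous function $U_1$, which vanishes at infinity, and $U(0)=dW(0)$ converges too. Recall also that $rW'=U-dW$.

We can thus choose $\alpha\in(0,W_1(0)/2)$ with the following property. As long as $W^0$ and $W^A$ are within distance $\alpha$ of $W_1$, (5.1) holds for $L[(W^0+W^A)/2]$ without the terms $\mp\delta/2$.

Fix $s_0$ such that $\|W^0(s)-W_1\|_{L^\infty}\le\alpha/2$ for $s\ge s_0$. Up to the corresponding time, $w_{A_0}-w_A$ solves a linear parabolic equation with uniformly bounded coefficients. Its datum is $\varepsilon$ times the reduced mass of $u_0$. Hence $D(s_0)\le C\varepsilon$ everywhere, and $D(s_0)\ge c\varepsilon$ on the compact set $\{\phi\ge\delta\}$.

For small $\varepsilon$, let $s_A$ be the first time after $s_0$ at which $\|W^A-W_1\|_{L^\infty}=\alpha$. By comparison,
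$$c\varepsilon e^{(\lambda-\eta)s}(\phi-\delta)\le D\le C\varepsilon e^{(\lambda+\eta)s}(\phi+\delta)\qquad\text{on }[s_0,s_A).$$
So $s_A$ is finite. Since $\alpha/2\le\|D(s_A)\|_{L^\infty}\le2\alpha$,
$$\frac{|\log\varepsilon|}{\lambda+\eta}-C\le s_A\le\frac{|\log\varepsilon|}{\lambda-\eta}+C.\tag{5.2}$$

**Step 2.** *After the exit.* We have $0\le W^A\le W^0$ and $s_A\to\infty$. By parabolic estimates, every sequence $A\uparrow A_0$ has a subsequence along which $W^A(s_A+\cdot)$ converges, uniformly in $r$ and locally uniformly in $s$. The limit $\hat W$ solves (1.2), with $0\le\hat W\le W_1$ and $\|\hat W(0)-W_1\|_{L^\infty}=\alpha$.

By Lemma 5.3, there is therefore $S>0$ such that, for every $A$ close to $A_0$,
$$\|W^A(s')\|_{L^\infty}\le\frac1{2d}\qquad\text{for some }s'\in[s_A,s_A+S].$$
Let $t'=T-e^{-s'}$. Comparison with the ordinary differential equation $w_t=dw^2$ gives $w_A\le e^{s'}/d$ on $[t',T)$. Before $t'$, we have $w_A\le w_{A_0}\le Ce^{s'}$. So $u_A$ extends beyond $T$. Since also $W^A(s_A,0)\ge W_1(0)/2$,
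$$ce^{s_A}\le\sup_{t\le T}\|u_A(t)\|_{L^\infty}\le Ce^{s_A}.$$
As $\eta$ is arbitrary, (5.2) concludes the proof. ∎

### 5.3. Conclusion

*Proof of Theorem 1.2.*

**Step 1.** *The threshold.* By comparison, the set of $A>0$ for which $u_A$ is global is an interval. It contains all small $A$ by Lemma 5.2(i), and it is bounded by Lemma 5.1.

It is also open. Indeed, if $u_A$ is global, then $\sup_rh(t_0,r)<1$ at some time $t_0$, by Lemma 5.2(iii). By continuous dependence and the mass bound $h\le CAr^{-m}$, Lemma 5.2(i) applies at $t_0$ to all nearby amplitudes.

The interval is therefore $(0,A_*)$ with $A_*<\infty$, and $u_{A_*}$ blows up in finite time. The decay for $A<A_*$ is Lemma 5.2(iii).

**Step 2.** *The threshold profile is not $U_0$.* Letting $A\uparrow A_*$ in Lemma 5.1, we see that $u_{A_*}$ satisfies $\langle h(t)\rangle_\sigma\le\ell_*$ for all $t<T$ and $\sigma>0$. Suppose that it blows up with profile $U_n$. Rescaling and Fatou's lemma give $\langle h_n\rangle_\sigma\le\ell_*$ for all $\sigma$. Letting $\sigma\to\infty$, we get $\ell_n\le\ell_*<4$, so $n\ge1$.

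Together with Proposition 2.1 and Theorem 1.1, this proves (iii) and the first assertion of (i).

**Step 3.** *One-humped data.* Let $d\le9$ and let $u_0$ be one-humped. For every $A$, the function $h-2$ changes sign at most twice at $t=0$. It is negative for large $r$, uniformly in time. By (2.2) and the monotonicity of the number of sign changes [25, Section 52], it changes sign at most twice at all times. Since $h_n-2$ changes sign $n+1$ times, the profile of any $u_{A_0}$ with $A_0\ge A_*$ is $U_0$ or $U_1$. By Step 2, that of $u_{A_*}$ is $U_1$.

Suppose now that $u_{A_0}$ has profile $U_1$ and blow-up time $T$. For $t$ close to $T$, both sign changes occur in $\{r<C\sqrt{T-t}\}$, so $h\le2$ outside this ball. Let $A<A_0$ be close to $A_0$. By Proposition 5.4, $u_A$ is smooth at time $T$, and by comparison its function $h$ satisfies $h(T,\cdot)\le2$. Lemma 5.2(ii) shows that $u_A$ is global and that
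$$\sup_{t\ge T}\|u_A(t)\|_{L^\infty}\le C\|u_A(T)\|_{L^\infty}.$$
Hence $A_0=A_*$, which completes the proof of (i). The last inequality and Proposition 5.4 give (1.4). ∎

## Appendix. The constants

The constants used in Lemma 3.6 and Proposition 4.1 are the following.

| $m$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| $\mu_0$ | 0.79 | 1.4 | 1.9 | 2.4 | 2.8 | 3.2 | 3.6 |
| $K$ | 0.9 | 0.64 | 0.52 | 0.14 | 0.08 | 0.043 | 0.018 |
| $\kappa$ | 0.79 | 0.47 | 0.36 | 0.09 | 0.05 | 0.026 | 0.011 |
| $\bar z$ | 4/3 | 1 | 1 | 0.26 | 0.16 | 0.1 | 0.042 |
| $\bar p$ | – | – | – | 1 | 0.7 | 0.45 | 0.2 |

Recall that $G(k)=k^2+k^3/3$, $\hat q=2m+\max(2,\sqrt{2m})$ and $\bar q=2m+\bar p$.

**Lemma A.1.** *These constants satisfy*
$$m\big(1-e^{-\pi/\sqrt{\hat q}}\big)\ge\mu_0,\tag{A.1}$$
$$mG(K)+\sqrt{2m}\Big(\frac\pi4\mu_0K^2+\frac{K^3}3\Big)>2\qquad(m\le3),\tag{A.2}$$
$$\frac1{G(K)}\Big[G(-\kappa)+1.28\sqrt{\frac{2-\kappa}m}\Big(\mu_0-\frac\kappa8\Big)\kappa^2\Big]>1,\tag{A.3}$$
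$$\frac{2mG(-\kappa)+\kappa^2\bar z}{\bar z^2}<1,\tag{A.4}$$
$$\max\Big(\frac{8-m}{m\gamma_m},\frac{\bar z}{\sqrt{2m}}\Big)\le K,\qquad m(2+K)e^{K/\sqrt{2m}}\le\bar q\qquad(m\ge4),\tag{A.5}$$
$$1-\frac{\bar q}{16}-\frac{\bar p}{\sqrt{\bar q}}\operatorname{artanh}\frac m{2\sqrt{\bar q}}>\frac{\bar z}2\qquad(m\ge4).\tag{A.6}$$

*Proof.* The left-hand sides take the following values, up to one unit in the last digit.

| $m$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| (A.1) | 0.792 | 1.445 | 1.982 | 2.460 | 2.897 | 3.301 | 3.680 |
| (A.2) | 2.107 | 2.069 | 2.055 | – | – | – | – |
| (A.3) | 1.013 | 1.042 | 1.077 | 1.22 | 1.22 | 1.20 | 1.28 |
| (A.4) | 0.985 | 0.966 | 0.814 | 0.961 | 0.976 | 0.811 | 0.960 |
| (A.5), first | – | – | – | 0.1349 | 0.0785 | 0.0426 | 0.01786 |
| (A.5), second | – | – | – | 8.994 | 10.666 | 12.411 | 14.194 |
| (A.6) | – | – | – | 0.169 | 0.116 | 0.062 | 0.025 |

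All the inequalities follow. ∎
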